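# Polynomial lower bounds for geometric degeneracy testing in algebraic decision trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded-degree algebraic decision tree that decides whether four of $n$ points in the plane are cocircular has depth $\Omega(n^{6/5-\delta})$, for every $\delta>0$. The same holds for four coplanar points in space. For affine degeneracy in $\mathbb R^d$ we prove the lower bound $n^{2^{\Omega(\sqrt{\log d})}}$. The exponents do not depend on the degree of the tree, and the bounds hold for randomized trees. The best previous lower bound for these problems in this model was $\Omega(n\log n)$.

## 1. Introduction

*Affine degeneracy* asks whether some $d+1$ of $n$ given points in $\mathbb R^d$ lie on a hyperplane. *Cocircularity* asks whether some four of $n$ given points in the plane lie on a circle or a line. Whether these problems have algebraic decision trees of near-linear depth is a long-standing question. We show that they do not, for cocircularity and for every $d\ge3$.

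### The model

A decision tree is a finite tree that branches on the signs of real polynomials in the input. Call a polynomial a **$k$-test** if it has degree at most $k$ **or** involves at most $k$ of the input points. A **$k$-tree** uses only $k$-tests. A randomized $k$-tree is a finitely supported distribution on $k$-trees that errs with probability at most $1/3$ on every input.

This covers the classical model of Steele and Yao [20] and Ben-Or [4], in which a test of bounded degree may involve all the inputs. It also covers the model of Barba et al. [3] and Chan and Zheng [6], in which both the degree and the number of inputs are bounded.

### Previous results

To my knowledge, the best lower bound known for either problem, in any fixed dimension, is $\Omega(n\log n)$ [4, 20]; see [12] for randomized trees. Methods that count components, Betti numbers or faces cannot give more, since these quantities are $n^{O(n)}$ here. In fact Grigoriev [11] showed that $O(n\log n)$ tests suffice if the polynomials are unrestricted.

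Larger bounds are known when the tree may evaluate only the predicate that defines the problem. Erickson and Seidel [10] and Erickson [8] proved that affine degeneracy needs $\Omega(n^d)$ orientation tests, matching the $O(n^d)$ algorithm of [7]. The paper [10] also treats in-circle tests.

Such restricted bounds need not survive a small enlargement of the set of tests. For example, 3SUM needs $\Omega(n^2)$ linear tests on three inputs [9], yet Kane, Lovett and Moran [14] solve it with $O(n\log^2n)$ linear tests on six inputs. So 3SUM-hardness gives no polynomially superlinear bound for decision trees. The 3SUM hypothesis for running time has now been refuted as well [1].

For nonlinear problems, Barba et al. [3] introduced an algebraic form of Fredman's trick that gives polynomial savings in depth. It was developed further in [2, 5]. Chan and Zheng [6] asked whether near-linear depth as in [14] is possible for Hopcroft's problem, which is nonlinear, and pointed out consequences for affine degeneracy.

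### New results

Implied constants may depend on $k$, $d$ and $\delta$. All three theorems hold for randomized trees.

**Theorem 1.** Fix $k$ and $\delta>0$. Every $k$-tree for cocircularity has depth $\Omega(n^{6/5-\delta})$. So does every $k$-tree for affine degeneracy in any fixed dimension $d\ge3$.

**Theorem 2.** Let $r\ge2$ be a power of two and let $d\ge 2(4r^2+4)^{\log_2r}$. For every fixed $k$, every $k$-tree for affine degeneracy in $\mathbb R^d$ has depth $\Omega(n^{r/2})$. In particular, the exponent is $2^{\Omega(\sqrt{\log d})}$, however large $k$ is compared with $d$.

**Theorem 3.**

(a) Given two lists of $n$ vectors in $\mathbb R^{2k+1}$, a $k$-tree needs depth at least $n^2/(3k^2)$ to decide whether a vector of the first list is orthogonal to a vector of the second.

(b) Consider trees whose tests have arbitrary degree but involve at most $k$ of $n$ planar points. They need depth $\Omega(n^{6/5-\delta})$ to decide whether two pairs of points span parallel segments. The same bound holds for deciding whether some distance occurs twice.

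On the line, the repeated-distance problem has depth $O(n\log^2n)$ with tests on eight points [14]. Thus the theorem of Kane, Lovett and Moran has no general extension to quadratic predicates.

The results do not cover three collinear points in the plane or the planar Hopcroft problem. They do not apply to algebraic computation trees, whose tests can have both unbounded degree and unboundedly many inputs. I do not claim that the exponents $6/5$ and $r/2$ are tight.

### The idea

Barba et al. [3] split the inputs of a polynomial test into two groups. They read the test as the position of a point, built from one group, relative to a curve built from the other. The same points and curves serve many tests, and range searching resolves these tests in bulk.

A similar grouping appears in our adversary's construction. The input consists of $2m$ clusters. We arrange that a certain pair of points from cluster $a$ and a certain pair from cluster $b$ are cocircular when, to leading order, a point built from $a$ lies on a hyperplane built from $b$. Sharing lets about $m^{5/3}$ input points carry $m^2$ such tests. This time the incidence problem has dimension larger than $k$, and we show that no $k$-test can rule out more than $k^2$ of the incidences.

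Several other ingredients have precedents. Infinitesimal adversaries appear in [9, 10]. Widely separated scales were used against bounded-degree tests by Grigoriev, Karpinski and Yao [13]. Our sparse, locally independent vectors follow Siegel's hashing [19]. The proof of Lemma 8 uses the principle behind the Shpilka–Volkovich generator [18].

## 2. The adversary

"Generic" means outside the zero set of some nonzero polynomial.

**Definition.** Let $(G_e)_{e\in E}$ be a finite family of polynomials on $\mathbb R^N$, and let $\mathcal C$ be a class of polynomials. The family is **$\kappa$-evasive for $\mathcal C$** if the following holds. For every finite set $\mathcal F$ of nonzero members of $\mathcal C$, there are a point $x$ and continuous paths $\gamma_e:[0,1]\to\mathbb R^N$ starting at $x$ such that:

- **(E1)** $G_e$ has nonzero, opposite signs at the two ends of $\gamma_e$;
- **(E2)** each $F\in\mathcal F$ is nonzero at $x$ and has a zero on $\gamma_e$ for at most $\kappa$ indices $e$.

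**Lemma 4.** Let $Y\subseteq\mathbb R^N$ be nowhere dense and contain the zero set of every $G_e$. If $(G_e)$ is $\kappa$-evasive for $\mathcal C$, then every randomized tree for $Y$ with tests in $\mathcal C$ has depth at least $|E|/(3\kappa)$.

*Proof.* Let $\mathcal F$ consist of all nonzero tests of all trees in the support. By compactness, (E1) and (E2) survive a small common translation of the paths, so we may assume $x\notin Y$. By (E1), each $\gamma_e$ contains a point $x_e\in Y$.

A test with no zero on $\gamma_e$ has the same sign at $x$ and $x_e$. Hence a tree of depth $h$ separates $x$ from at most $\kappa h$ of the $x_e$. The random tree must separate $x$ from each $x_e$ with probability at least $1/3$. So $\kappa h\ge|E|/3$. ∎

The next lemma lets us pass to limiting configurations. For a nonzero polynomial $H(t,y)$ with $t=(t_1,\dots,t_p)$, let $\operatorname{in}(H)\in\mathbb R[y]$ be the coefficient of the monomial in $t$ with lexicographically smallest exponent vector.

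**Lemma 5.** Let $\Phi(t,y)$ be a polynomial map into $\mathbb R^N$. Suppose that:

- $\mathcal C$ is closed under directional derivatives;
- $\operatorname{in}(F\circ\Phi)\in\mathcal C'$ whenever $F\in\mathcal C$ and $F\circ\Phi\ne0$;
- all $G_e\circ\Phi$ are nonzero, and $(\operatorname{in}(G_e\circ\Phi))$ is $\kappa$-evasive for $\mathcal C'$.

Then $(G_e)$ is $\kappa$-evasive for $\mathcal C$.

*Proof.* Given $\mathcal F$, choose a vector $\xi$ at which the top-degree part of every $F\in\mathcal F$ is nonzero. Then $\partial_\xi^{\deg F}F$ is a nonzero constant. So there is a least $j=j(F)$ for which $F^*=\partial_\xi^jF$ satisfies $F^*\circ\Phi\ne0$. Take paths $\gamma_e$ for the set $\{\operatorname{in}(F^*\circ\Phi):F\in\mathcal F\}$.

For $0<t_1\ll\dots\ll t_p\ll1$, a polynomial $H(t,\cdot)$ has the sign of $\operatorname{in}(H)$ on any given compact set where $\operatorname{in}(H)$ has no zero. We can therefore fix $t$ so that the paths $\Phi(t,\gamma_e)$ satisfy (E1), and satisfy (E2) for the polynomials $F^*$.

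At points $x$ of these paths,
$$F(x+\zeta\xi)=\zeta^jF^*(x)/j!+O(\zeta^{j+1})$$
uniformly. Translating all paths by $\zeta\xi$, for small $\zeta>0$, gives (E2) for $\mathcal F$ and preserves (E1). ∎

The $k$-tests are closed under directional derivatives, and so are the tests on at most $k$ points.

We prove evasiveness with the following criterion. Write $G^\nu=\prod_eG_e^{\nu_e}$ and $|\nu|=\sum_e\nu_e$.

**Lemma 6.** Let $x(\theta,\varepsilon)\in\mathbb R^N$ depend rationally on a parameter vector $\theta$ and polynomially on $\varepsilon$. Suppose that:

1. $G_e(x(\theta,\varepsilon))=\varepsilon\,\tau_e(\theta)$ with $\tau_e\not\equiv0$, for every $e$.
2. For generic $\theta$ and every $e$, there is a continuous map $x_e(\varepsilon,c)$ with $x_e(\varepsilon,0)=x(\theta,\varepsilon)$. At $x_e(\varepsilon,c)$ we have $G_e=\varepsilon\tau_e+c$, and $G_{e'}=\varepsilon\tau_{e'}$ for all $e'\ne e$.
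3. Every nonzero $F\in\mathcal C$ is, for some $j$, a finite sum $\sum_{|\nu|\ge j}F_\nu G^\nu$ in which all $\nu$ are supported on one set $E_F$ of size at most $\kappa$. The $F_\nu$ are rational functions defined at $x(\theta,0)$ for generic $\theta$, and
$$\sum_{|\nu|=j}F_\nu(x(\theta,0))\,\tau(\theta)^\nu\not\equiv0. \tag{1}$$

Then $(G_e)$ is $\kappa$-evasive for $\mathcal C$.

*Proof.* Given $\mathcal F$, fix a generic $\theta$ at which all the $\tau_e$ and the finitely many sums (1) are nonzero. Let $\gamma_e$ be traced by $x_e(\varepsilon,c)$ as $c$ runs from $0$ to $-2\varepsilon\tau_e$. This gives (E1) for every $\varepsilon>0$.

As $\varepsilon\to0$, the paths shrink to $x(\theta,0)$. At the starting point, and along every $\gamma_e$ with $e\notin E_F$, we have $G^\nu=\varepsilon^{|\nu|}\tau^\nu$ for each $\nu$ in the expansion of $F$. There $F/\varepsilon^j$ converges uniformly to the nonzero number (1). This gives (E2) for small $\varepsilon$. ∎

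## 3. An evasive incidence problem

Let $A$ be a set of $m$ indices. For $a\in A$, let $\ell_a\in\mathbb R^h$ be a vector that may depend rationally on parameters $K$.

The variables are $K$, a *left group* $(u_a,p_a)\in\mathbb R\times\mathbb R^h$ for each $a\in A$, and a *right group* $(v_b,q_b)\in\mathbb R\times\mathbb R^h$ for each $b\in A$. Put
$$G_{ab}=u_av_b+\ell_b\cdot p_a+\ell_a\cdot q_b. \tag{2}$$
This is the inner product of $(u_a,p_a,\ell_a)$ and $(v_b,\ell_b,q_b)$.

To make $G_{ab}$ a polynomial, multiply it by any nonzero polynomial in $K$ that clears its denominators. Such factors do not affect the conditions of Lemma 6, because $K$ will be constant along our paths. We therefore omit them.

Call a polynomial **local** if it involves only $K$, at most $k$ left groups and at most $k$ right groups. Call it **narrow** if it involves at most $k$ of the vectors $p_a$ and at most $k$ of the vectors $q_b$. A narrow polynomial may involve all of $K$, $u$ and $v$.

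**Proposition 7.** For every $k$ there is a $D=D(k)$ with the following property. Suppose that

- **(H1)** for generic $K$, any $k$ or fewer of the $\ell_a$ are linearly independent.

Then $(G_{ab})$ is $k^2$-evasive for the local polynomials. Suppose in addition that

- **(H2)** each $\ell_a$ is a polynomial vector divided by a polynomial, both of degree at most $2$, and no nonzero polynomial $\Psi(K,u,v)$ of degree at most $D$ vanishes identically in $K,\alpha,\beta$ under the substitution $u_a=\ell_a\cdot\alpha$, $v_b=\ell_b\cdot\beta$.

Then $(G_{ab})$ is $k^2$-evasive for the class consisting of the local polynomials and the narrow polynomials of degree at most $3k$.

*Proof.* We verify the conditions of Lemma 6.

*Condition 1.* Let $\theta=(K,\alpha,\beta,g,\mu)$, with $\alpha,\beta\in\mathbb R^h$ and $g,\mu\in\mathbb R^{h\times h}$. Define $x(\theta,\varepsilon)$ by
$$u_a=\ell_a\cdot\alpha,\qquad v_b=\ell_b\cdot\beta,\qquad p_a=-g^{\mathsf T}\ell_a-u_a\beta,\qquad q_b=(g+\varepsilon\mu)\ell_b .$$
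Then $G_{ab}=\varepsilon\tau_{ab}$ with $\tau_{ab}=\ell_a^{\mathsf T}\mu\,\ell_b$.

*Condition 2.* Fix $(a,b)$. Write $c=zz'$ with $z=\sqrt{|c|}$ and $z'=\operatorname{sign}(c)\sqrt{|c|}$. Make the two moves
$$(u_a,p_a)\mapsto(u_a+z,\;p_a-z\beta),\qquad (v_b,q_b)\mapsto(v_b+z',\;q_b-z'\alpha). \tag{3}$$
The first move alone changes each $G_{ab'}$ by $z(v_{b'}-\ell_{b'}\cdot\beta)=0$. The second alone likewise changes nothing. Together they add $zz'=c$ to $G_{ab}$ and leave all other values unchanged.

*Condition 3.* Let $F\ne0$ be in the class under consideration. Choose $A_0,B_0\subseteq A$, each of size at most $k$, that contain the indices of the $p_a$ and the $q_b$ in $F$, respectively. If $F$ is local, let them contain the indices of all its groups. Put $E_F=A_0\times B_0$.

By (H1) there is a set $I$ of $|A_0|$ coordinates on which the vectors $(\ell_a)_{a\in A_0}$ have a generically nonzero minor. For each $b\in B_0$, use Cramer's rule to solve the equations (2), $a\in A_0$, for the $I$-coordinates of $q_b$. Substituting into $F$ gives
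$$F=\sum_\nu F_\nu(K,u,v,\omega)\,G^\nu .$$
Here $\omega$ consists of the $p_a$ for $a\in A_0$ and the coordinates outside $I$ of the $q_b$ for $b\in B_0$. Each $F_\nu$ is a polynomial in $u,v,\omega$ with coefficients rational in $K$. Let $j$ be the least $|\nu|$ with $F_\nu\ne0$.

Fix a generic $K$ and any $\alpha,\beta$. Since the minor is nonzero, we can prescribe freely both the vectors $\ell_a^{\mathsf T}g$ for $a\in A_0$ and the rows of $g$ outside $I$. The $\ell_b$ for $b\in B_0$ are independent. Hence, as $g$ varies, $\omega$ takes every value at $x(\theta,0)$. Independently, as $\mu$ varies, $(\tau_{ab})_{(a,b)\in E_F}$ takes every value.

Suppose the sum (1) vanishes identically. View $\sum_{|\nu|=j}F_\nu\tau^\nu$ as a polynomial in $(\omega,\tau)$, and take one of its nonzero coefficients. After clearing denominators, this is a nonzero polynomial $\Psi(K,u,v)$ that vanishes under $u_a=\ell_a\cdot\alpha$, $v_b=\ell_b\cdot\beta$.

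If $F$ is local, $\Psi$ involves only $K$, $(u_a)_{a\in A_0}$ and $(v_b)_{b\in B_0}$. By (H1) these $u_a$ and $v_b$ take all values as $\alpha,\beta$ vary, a contradiction.

Otherwise $\deg F\le3k$ and (H2) holds. Cramer's rule used at most $2k$ of the vectors $\ell_a$. So the substituted expressions have a common denominator, and its degree and the degrees of the numerators are bounded in terms of $k$ alone. Hence we may take $\deg\Psi\le D(k)$ for a function $D(k)$ independent of $m$ and $h$. This contradicts (H2). ∎

**Proof of Theorem 3(a).** Take $A=\{1,\dots,n\}$ and $\ell_a=(1,a,\dots,a^{k-1})$, so that (H1) holds. Let $\Phi$ produce the vectors $\lambda_a(u_a,p_a,\ell_a)$ and $\lambda'_b(v_b,\ell_b,q_b)$, where the $\lambda_a,\lambda'_b$ are the small parameters of Lemma 5. The inner products are $\lambda_a\lambda'_bG_{ab}$.

If $F$ is a $k$-test, each monomial in the small parameters occurring in $F\circ\Phi$ contains at most $k$ of them. Its coefficient involves only the corresponding groups, so it is local. Apply Proposition 7, Lemma 5 and Lemma 4. ∎

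## 4. Sparse vectors from slopes

To express (2) with four planar points, we need vectors $\ell_a$ that each read only two planar points.

Let $A$ be the edge set of a bipartite graph with $s$ vertices on each side. The parameters $K$ place each vertex $i$ at a point $K_i=(x_i,y_i)$. For an edge $a=ii'$, put
$$\Delta_a=x_{i'}-x_i,\qquad \sigma_a=(y_{i'}-y_i)/\Delta_a .$$
Let $\ell_a\in\mathbb R^{4s}$ be the gradient of the slope $\sigma_a$. If $\alpha$ assigns a velocity $(\alpha_i^x,\alpha_i^y)$ to each vertex, then
$$\ell_a\cdot\alpha=\frac{(\alpha^y_{i'}-\alpha^y_i)-\sigma_a(\alpha^x_{i'}-\alpha^x_i)}{\Delta_a}. \tag{4}$$

We use the following theorem of Pollaczek-Geiringer [17] and Laman [15]; see also [16].

> If every set of $w\ge2$ vertices of a graph spans at most $2w-3$ edges, then for generic $K$ the linear forms $\alpha\mapsto(K_{i'}-K_i)\cdot(\alpha_{i'}-\alpha_i)$, one for each edge $ii'$, are linearly independent.

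Rotating all velocities by $90^\circ$ turns these forms into nonzero multiples of (4). So the same condition makes the $\ell_a$ independent.

**Lemma 8.** Fix $k$, $D$ and $0<\delta<1/2$. For every large $s$ there is such a graph with $m=\lfloor s^{3/2-\delta}\rfloor$ edges that satisfies (H1) and (H2).

*Proof.* Choose $\chi\in(1,2)$ with $2-1/\chi>3/2-\delta$, and an integer $w_0>\max\{2k,\,4D/(2-\chi)\}$. Include each edge independently with probability $s^{-1/\chi}$. The expected number of edges is $s^{2-1/\chi}$.

For $3\le w\le w_0$ and $f>1+\chi(w-2)$, the expected number of subgraphs with $w$ vertices and $f$ edges is $O(s^{w-f/\chi})=o(s^{2-1/\chi})$. Delete an edge from each such subgraph. Some outcome retains at least $m$ edges, and we keep exactly $m$. In the resulting graph, every set of $w$ vertices with $2\le w\le w_0$ spans at most
$$1+\chi(w-2)\le\min\{2w-3,\ \chi w\} \tag{5}$$
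edges. This gives (H1). The degree bounds in (H2) follow from (4).

It remains to exclude a polynomial $\Psi\ne0$ of degree at most $D$. Let $K^0$ place all left vertices at $(0,0)$ and all right vertices at $(1,0)$. Expand $\Psi$ in the variables $K-K^0$, $u$, $v$, and choose one of its monomials. The variables of this monomial belong to vertices and edges that together cover at most $2D$ vertices.

Enlarge this vertex set by repeatedly adding a vertex with at least two neighbours in it. When the set has $w$ vertices, it spans at least $2(w-2D)$ edges. By (5), its size can never exceed $4D/(2-\chi)$. We end with a set $W$ of fewer than $w_0$ vertices, such that every outside vertex has at most one neighbour in $W$.

Set $K_i=K_i^0$ for $i\notin W$, and set $u_a=v_a=0$ for every edge not contained in $W$. The chosen monomial survives. Give the remaining variables generic values. Then:

- $\Psi\ne0$, and all $\Delta_a\ne0$;
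- the edges inside $W$ have independent $\ell_a$;
- the edges with exactly one end in $W$ have nonzero slope.

We construct $\alpha$ with $\ell_a\cdot\alpha=u_a$ for all edges $a$. By independence, choose velocities on $W$ that satisfy the edges inside $W$. If an outside vertex has an edge $a$ to $W$, give it the horizontal velocity that makes $\ell_a\cdot\alpha=0$. This is possible by (4), since $\sigma_a\ne0$. Give all other vertices velocity zero. An edge with both ends outside $W$ has slope zero and horizontal velocities at both ends, so it also has $\ell_a\cdot\alpha=0$.

Construct $\beta$ from $v$ in the same way. Thus $\Psi$ does not vanish identically under the substitution in (H2). ∎

## 5. Four points in the plane

We may assume $\delta<1/2$. Take the graph of Lemma 8 with $D=D(k)$ and with $s$ as large as possible subject to $4ms\le n$. Then
$$m^2=\Omega\big(n^{(3-2\delta)/(5/2-\delta)}\big)=\Omega(n^{6/5-\delta}).$$

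We use points $P_{a,i}$ and $Q_{b,i}$, for all edges $a,b$ and all vertices $i$. The map $\Phi$ sends any remaining input points to the origin. With a pair of edges $a=ii'$ and $b=jj'$ we associate the quadruple
$$P=P_{a,j},\qquad P'=P_{a,j'},\qquad Q=Q_{b,i},\qquad Q'=Q_{b,i'}.$$

Write $p_{a,i},q_{b,i}\in\mathbb R^2$ for the components of $p_a,q_b$ at vertex $i$. Let $S_c(x,y)=(x,y+cx)$ be the shear that adds $c$ to every slope.

**Proof of Theorem 1.** Define cluster centres $X_a=(-tu_a,0)$ and $Y_b=(1,tv_b/2)$, and put
$$P_{a,i}=X_a+\lambda_a\Delta_a\,S_{-\sigma_a}(K_i+t^2p_{a,i}),$$
$$Q_{b,i}=Y_b+\lambda'_b\Delta_b\,S_{tv_b-\sigma_b}(K_i+t^2q_{b,i}).$$
The map $\Phi$ outputs these points with every $y$-coordinate multiplied by $\eta$. The small parameters are ordered with $\eta$ first, then all the $\lambda_a,\lambda'_b$, then $t$. The factors $\Delta_a,\Delta_b$ cancel the denominators of the shears. So $\Phi$ is polynomial, of degree at most $3$ in $(K,u,v,p,q)$.

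*The tests.* If $F$ involves at most $k$ points, then $\operatorname{in}(F\circ\Phi)$ is local. Suppose instead that $\deg F\le k$. Then $F\circ\Phi$ has degree at most $k$ in the parameters $\lambda,\lambda'$. The vector $p_a$ occurs only in terms divisible by $\lambda_a$, and $q_b$ only in terms divisible by $\lambda'_b$. So $\operatorname{in}(F\circ\Phi)$ is narrow and has degree at most $3k$.

*The in-circle determinants.* Four points are cocircular exactly when the determinant with rows $(1,x,x^2+y^2,y)$ vanishes. After replacing $y$ by $\eta y$, this determinant becomes $\eta\Pi+O(\eta^3)$, where $\Pi$ is the determinant with rows $(1,x,x^2,y)$.

Write $P'-P=\lambda_a(c_1,c_2)$, $Q'-Q=\lambda'_b(d_1,d_2)$ and $Y_b-X_a=(e_1,e_2)$. In $\Pi(P,P',Q,Q')$, subtract the first row from the second and the third from the fourth. This shows that $\Pi$ is divisible by $\lambda_a\lambda'_b$. Since $\Pi$ is invariant under translation, we may move $X_a$ to the origin. The coefficient of $\lambda_a\lambda'_b$ is then
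$$\det\begin{pmatrix}1&0&0&0\\0&c_1&0&c_2\\1&e_1&e_1^2&e_2\\0&d_1&2e_1d_1&d_2\end{pmatrix}
=e_1^2c_1d_1\left(\frac{c_2}{c_1}+\frac{d_2}{d_1}-\frac{2e_2}{e_1}\right). \tag{6}$$

Since the vectors $\ell_a$ are the gradients of the slopes,
$$\begin{aligned}
c_2/c_1&=\sigma_b-\sigma_a+t^2\,\ell_b\cdot p_a+O(t^4),\\
d_2/d_1&=\sigma_a-\sigma_b+tv_b+t^2\,\ell_a\cdot q_b+O(t^4),\\
2e_2/e_1&=tv_b/(1+tu_a)=tv_b-t^2u_av_b+O(t^3).
\end{aligned}$$
So the bracket in (6) is $t^2G_{ab}+O(t^3)$. At $t=0$ we have $e_1=1$ and $c_1=d_1=\Delta_a\Delta_b$. The initial coefficient of the in-circle determinant is therefore $\Delta_a^2\Delta_b^2\,G_{ab}$.

By Proposition 7 and Lemma 5, these $m^2$ in-circle determinants are $k^2$-evasive for $k$-tests. Lemma 4 gives depth at least $m^2/(3k^2)=\Omega(n^{6/5-\delta})$.

*Affine degeneracy.* For $d\ge3$, map each planar point to $(x,y,x^2+y^2,0,\dots,0)$, and add the last $d-3$ standard unit vectors as further points. The orientation determinant of four lifted points and the added points is, up to sign, the in-circle determinant. A $k$-test becomes a $2k$-test of the planar points. Apply the planar construction with $2k$ in place of $k$, then Lemma 5 with no small parameters, and then Lemma 4. ∎

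**Proof of Theorem 3(b).** Now fix $K$ at a generic numerical value, so that the $\ell_a$ are constants satisfying (H1). Put $X_a=(1,\sigma_a+tu_a)$ and $Y_b=(0,-\sigma_b)$, and
$$P_{a,i}=X_a+\lambda\Delta_aS_{\sigma_a}(t\,p_{a,i}),\qquad Q_{b,i}=Y_b+\lambda\Delta_bS_{\sigma_b}(v_bK_i-t\,q_{b,i}).$$
The small parameters are $\lambda$ and then $t$. A test on at most $k$ points has a local initial coefficient.

Write $(P'-Q')-(P-Q)=\lambda Z$, and let $\varphi(x,y)=y-(\sigma_a+\sigma_b+tu_a)x$. By (4), up to $O(t^2)$:

- the term $P'-P$ contributes $t\Delta_a\Delta_b\,\ell_b\cdot p_a$ to $\varphi(Z)$;
- the term $-(Q'-Q)$ contributes $t\Delta_a\Delta_b(u_av_b+\ell_a\cdot q_b)$.

Hence $\varphi(Z)=t\Delta_a\Delta_bG_{ab}+O(t^2)$. The polynomial that detects parallel segments is
$$\det(P-Q,\;P'-Q')=\lambda\varphi(Z)+O(\lambda^2).$$

For distances, use the centres $X_a=(-\sigma_a-tu_a,1)$ and $Y_b=(\sigma_b,0)$ instead. Then
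$$|P'-Q'|^2-|P-Q|^2=2\lambda\varphi(Z)+O(\lambda^2).$$

In both cases the initial coefficient is a nonzero constant times $G_{ab}$. Apply the first part of Proposition 7, then Lemmas 5 and 4. ∎

## 6. Unbounded exponents

We prove Theorem 2 by substituting the construction (2) into itself. Fix $r$ and $k$. Let $T=2r^2+1$, let $s$ be large, and let $A$ be a set of $m=s^r$ indices. Write $[s]=\{1,\dots,s\}$.

### Locally independent vectors

**Lemma 9.** There are maps $H_1,\dots,H_T:A\to[s]$ with the following property. Every nonempty $S\subseteq A$ with $|S|\le k$ has an element $a$ such that $H_l(a)\in H_l(S\setminus\{a\})$ for at most $2r$ indices $l$.

*Proof.* Choose the maps uniformly at random. For a set $S$ of size $w\le k$, expose the values $H_l(a)$ one at a time. Call a value a *repeat* if it equals an earlier value of the same map. Each value is a repeat with conditional probability at most $k/s$. So there are more than $rw$ repeats with probability $O(s^{-rw-1})$.

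There are at most $s^{rw}$ sets of size $w$. Hence, for some choice of the maps, every set of size $w\le k$ has at most $rw$ repeats. Such a set has at most $2rw$ pairs $(a,l)$ with $H_l(a)\in H_l(S\setminus\{a\})$. Average over $a$. ∎

For $\rho\le r$, let $I_\rho=[T]\times[s]^\rho$. For $e=(e_1,\dots,e_\rho)\in A^\rho$, let $\ell_e\in\mathbb R^{I_\rho}$ have ones at the $T$ positions $(l,H_l(e_1),\dots,H_l(e_\rho))$ and zeros elsewhere. A **box** is a product $A_1\times\dots\times A_\rho\subseteq A^\rho$ with $1\le|A_i|\le k$.

**Lemma 10.** The vectors $\ell_e$ indexed by a box are linearly independent.

*Proof.* Let $S$ be a nonempty subset of the box. Choose $e_1$ by applying Lemma 9 to the set of first coordinates of $S$. Choose $e_2$ by applying it to the second coordinates of those members of $S$ that start with $e_1$, and continue in this way. This yields some $e\in S$.

At most $2r\rho<T$ indices $l$ are exceptional in some step. Take any other $l$. Each $e'\in S\setminus\{e\}$ is separated from $e$ by $H_l$ at the first coordinate where they differ. So $\ell_e$ is nonzero at a position where all other vectors indexed by $S$ vanish. Hence $S$ is not the support of a linear dependence. ∎

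### The recursive system

For $\rho=1,2,4,\dots,r$ we define a *system of level $\rho$*. It consists of variables and polynomials $(G_e)_{e\in A^\rho}$. Each variable has an *owner* $(i,a)\in[\rho]\times A$, and $G_e$ involves only variables with owners $(i,e_i)$. The variables *of a box* $A_1\times\dots\times A_\rho$ are those whose owner $(i,a)$ has $a\in A_i$.

At level $1$ there is one variable $x_a$ for each owner $(1,a)$, and $G_a=x_a$.

At level $2\rho$, take disjoint copies $U$, $V$, $(P_j)_{j\in I_\rho}$ and $(Q_j)_{j\in I_\rho}$ of the level-$\rho$ system. In $V$ and the $Q_j$, shift each owner $(i,a)$ to $(\rho+i,a)$. Write $U_e,V_f,P_{j,e},Q_{j,f}$ for the polynomials of the copies. For $e,f\in A^\rho$, set
$$G_{ef}=U_eV_f+\ell_f\cdot(P_{j,e})_j+\ell_e\cdot(Q_{j,f})_j. \tag{7}$$

We also define a polynomial map $x(\theta,\mu)$ that assigns values to the variables. We call $\mu\in\mathbb R^{I_\rho}$ its *key*. At level $1$, $\theta$ is empty and $x_a=\ell_a\cdot\mu$.

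At level $2\rho$, regard the key $\mu\in\mathbb R^{I_{2\rho}}$ as an $I_\rho\times I_\rho$ matrix. Its entry at $((l,y),(l',y'))$ is $\mu_{(l,y,y')}$ if $l=l'$, and zero otherwise. Thus $\ell_{ef}\cdot\mu=\ell_e^{\mathsf T}\mu\,\ell_f$.

The parameter $\theta$ consists of vectors $\alpha,\beta\in\mathbb R^{I_\rho}$, an arbitrary $I_\rho\times I_\rho$ matrix $g$, and a separate parameter vector for each copy. The copies receive the following keys:

- $U$ receives $\alpha$, and $V$ receives $\beta$;
- $P_j$ receives column $j$ of $-g-\alpha\beta^{\mathsf T}$;
- $Q_j$ receives row $j$ of $g+\mu$.

**Lemma 11.** At every level the following statements hold.

(a) $G_e(x(\theta,\mu))=\ell_e\cdot\mu$ for every $e$.

(b) For each $e$, there is a displacement of $x(\theta,\mu)$ that adds $c$ to $G_e$ and changes no other $G_{e'}$. It is continuous in $(\theta,\mu,c)$ and is zero at $c=0$.

(c) The variables of any box $B$ admit a polynomial change of coordinates, with polynomial inverse, in which the $G_e$ for $e\in B$ are among the new coordinates.

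(d) Let $B$ be a box. If a point $x^\circ$ and a key $\mu$ satisfy $G_e(x^\circ)=\ell_e\cdot\mu$ for all $e\in B$, then some $x(\theta,\mu)$ agrees with $x^\circ$ on the variables of $B$.

*Proof.* All four statements are immediate at level $1$. We pass from level $\rho$ to level $2\rho$.

(a) By induction, (7) equals
$$\ell_e^{\mathsf T}\big(\alpha\beta^{\mathsf T}+(-g-\alpha\beta^{\mathsf T})+(g+\mu)\big)\ell_f=\ell_e^{\mathsf T}\mu\,\ell_f .$$

(b) Write $c=zz'$ as in (3). Using (b) in the disjoint copies, add $z$ to $U_e$ and $-z\beta_j$ to each $P_{j,e}$. Also add $z'$ to $V_f$ and $-z'\alpha_j$ to each $Q_{j,f}$. As in (3), the only resulting change is that $G_{ef}$ increases by $zz'$.

(c) Write $B=B'\times B''$, and make the inductive change of coordinates in every copy. For each $f\in B''$, the expressions $\ell_e\cdot(Q_{j,f})_j$ with $e\in B'$ are independent linear forms in the coordinates $Q_{j,f}$, by Lemma 10. A linear change makes them coordinates. The other terms of (7) involve no variable of any $Q_j$, so adding them is an invertible triangular change.

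(d) Let $L'$ and $L''$ be the matrices with rows $(\ell_e)_{e\in B'}$ and $(\ell_f)_{f\in B''}$. Both have full row rank. Choose $\alpha,\beta$ with
$$L'\alpha=(U_e(x^\circ))_{e\in B'},\qquad L''\beta=(V_f(x^\circ))_{f\in B''}.$$
Let $P^\circ$ be the $B'\times I_\rho$ matrix of values $P_{j,e}(x^\circ)$. Let $Q^\circ$ be the $I_\rho\times B''$ matrix of values $Q_{j,f}(x^\circ)$. To apply (d) in every copy, we need a matrix $g$ with
$$L'g=-P^\circ-L'\alpha\beta^{\mathsf T},\qquad g\,L''^{\mathsf T}=Q^\circ-\mu\,L''^{\mathsf T}.$$

For $L',L''$ of full row rank, a system $L'g=X$, $gL''^{\mathsf T}=Y$ is solvable whenever $XL''^{\mathsf T}=L'Y$. Indeed, after changing bases it prescribes some rows and some columns of $g$, and the condition says that they agree where they meet. Here the condition reads
$$(L'\alpha)(L''\beta)^{\mathsf T}+P^\circ L''^{\mathsf T}+L'Q^\circ=L'\mu\,L''^{\mathsf T}.$$
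This is exactly the hypothesis on $x^\circ$. ∎

**Proposition 12.** The system of level $r$ is $k^r$-evasive for polynomials in at most $k$ variables.

*Proof.* Apply Lemma 6 to the family $x(\theta,\varepsilon\mu)$, with parameters $(\theta,\mu)$ and $\tau_e=\ell_e\cdot\mu$. Conditions 1 and 2 are Lemma 11(a) and (b).

Let $F\ne0$ involve at most $k$ variables. They are among the variables of some box $B$, and we take $E_F=B$. By (c),
$$F=\sum_\nu F_\nu(\omega)\,G^\nu,$$
where $\omega$ denotes the remaining new coordinates of the box. Let $j$ be the least $|\nu|$ with $F_\nu\ne0$.

By (c), and by (d) with key zero, $\omega$ takes every value at the points $x(\theta,0)$. By Lemma 10, $(\tau_e)_{e\in B}$ takes every value as $\mu$ varies. So the sum (1) is not identically zero. ∎

### From the system to a point set

**Proof of Theorem 2.** The number $N_\rho$ of variables satisfies $N_1=m$ and $N_{2\rho}=2(1+Ts^\rho)N_\rho$. Hence $N_r=O(ms^{r-1})=O(m^2)$.

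Each $\ell_e$ has exactly $T$ nonzero entries, all equal to $1$. So every level-$r$ polynomial $G_e$ arises from one fixed formula $\Gamma$ in $+$ and $\times$ by substituting variables for its leaves. The number of leaves is
$$\Lambda=(2T+2)^{\log_2r}=(4r^2+4)^{\log_2r}.$$

We write $\Gamma$ as a determinant, following Valiant [21]. Represent a leaf $y$ by a directed path of two edges, with weights $y$ and $1$. Represent sums by parallel composition and products by series composition. The resulting acyclic graph has at most $2\Lambda+1$ vertices, and $\Gamma$ is the total weight of its source-to-sink paths.

Let $M$ be its weighted adjacency matrix. Then $\det(\mathrm{Id}-M)=1$, and $\Gamma$ is an entry of $(\mathrm{Id}-M)^{-1}$. So $\pm\Gamma$ is a minor of $\mathrm{Id}-M$ of order at most $2\Lambda\le d$. Each column involves at most one leaf, because the head of a leaf's first edge has no other incoming edge. Pad the minor with an identity block to order $d$. Its columns $C_1,\dots,C_d$ are affine functions of one leaf each, possibly constant.

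Let $\Phi$ output the origin and the point $\lambda_{i,y}\,C_i(y)$ for every $i\in[d]$ and every variable $y$ of the system. The $\lambda_{i,y}$ are separate small parameters. There are $1+dN_r=O(m^2)$ points. Choose $s$ as large as possible with this number at most $n$, and send any remaining points to the origin. Then $m=\Omega(n^{1/2})$.

For each $e\in A^r$, the origin and $d$ suitable points have orientation determinant $\pm G_e$ times a product of small parameters. For a $k$-test $F$, the coefficient in $F\circ\Phi$ of any monomial in the small parameters involves at most $k$ variables of the system. By Proposition 12 and Lemmas 5 and 4, the depth is at least
$$m^r/(3k^r)=\Omega(n^{r/2}).$$

Finally, $\log_2(2\Lambda)\le2(\log_2r+1)^2$. For large $d$ we may therefore take $\log_2r=\lfloor\sqrt{(\log_2d)/2}\rfloor-1$. This gives the exponent $2^{\Omega(\sqrt{\log d})}$. ∎
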